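\documentclass[leqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\N{{\mathbf N}}
\def\Z{{\mathbf Z}}
\def\O{\mathcal O}
\def\dd{\mathrm d}
\def\e{{\rm e}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{\partial}
\def\si{\sigma}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up and slow decay in defocusing NLS]{Self-similar blow-up and slow decay for the defocusing nonlinear Schr\"odinger equation in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

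\begin{abstract}
We construct self-similar profiles without oscillating tail for the defocusing nonlinear Schr\"odinger equation in high dimension, and draw two consequences. First, for every power nonlinearity, finite time blow-up from regular and localized data occurs in all sufficiently large dimensions. The same threshold dimension works for the cubic power and all the higher ones. Second, for an interval of short range powers, there are global solutions with data of arbitrarily high regularity and decay which disperse more slowly than free waves, by a power of time. This also happens with a harmonic potential which decays in time. The profiles correspond to zeros of a nonlinear Stokes multiplier, which we find by a subharmonicity argument. No numerical computation is involved.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}

This paper deals with the defocusing equation
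\begin{equation}\label{eq:nls}
 i\d_t u+\frac12\Delta u=V(t,x)u+|u|^{2\si}u;\quad u_{\mid t=0}=u_0,
\end{equation}
where $x\in\R^d$, $t\ge0$ and $\si>0$. The data are taken in the spaces
\[
 \Sigma^m=\Big\{f\in L^2(\R^d)\ ;\ \|f\|_{\Sigma^m}:=\sum_{|\alpha|+|\alpha'|\le m}\|x^{\alpha'}\d^\alpha f\|_{L^2}<\infty\Big\},\qquad \Sigma=\Sigma^1 .
\]
Carles and Drumond Silva \cite{CDS} proved that if $V$ is at most quadratic in space, uniformly in time, and $(d-2)\si<2$, then solutions in $\Sigma$ are global. They also proved scattering, with optimal bounds on derivatives and momenta, when $V=\frac12\Omega(t)|x|^2$ with $\Omega$ decaying faster than $t^{-2-\varepsilon}$, $d\le3$, and $\si\ge2/d$ is an energy-subcritical integer. Their lens transform reduces the latter problem to an equation without potential, with a time dependent coupling constant.

These theorems are instances of two general expectations about a repulsive nonlinearity: it should not create singularities, and, if it is short range, it should not slow down dispersion. The restrictions on $\si$ mark the region where the conservation laws are strong enough to prove this. We ask what happens outside this region, where the question is already open in general for $V=0$. The first expectation is known to fail for a few values of $(d,\si)$. We show that it fails for every $\si$ once $d$ is large, and that the second one fails too, for the same reason.

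\subsection{Known results}

In this subsection, $V=0$. Global existence holds up to the energy-critical power $\si=2/(d-2)$ \cite{CKSTT,RV,Vi}. The supercritical case is one of the problems listed by Bourgain \cite{Bo}. After the work of Tao on systems \cite{Tao}, Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved that blow-up occurs for
\[
 (d,\si)\in\{(5,4),\,(6,2),\,(8,1),\,(9,1)\}.
\]
Their solutions follow an implosion of the compressible Euler equations, and some properties of the Euler profile are checked numerically. Non-radial and periodic versions are given in \cite{CGSS}. The result closest to ours is the recent preprint \cite{OAI}, which obtains stable self-similar blow-up on the twelve-dimensional torus, for a sufficiently large odd power. For the focusing equation, self-similar profiles are constructed in \cite{BMR} near the mass-critical power, and in \cite{DS}, with computer assistance, in the three-dimensional cubic case.
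\smallbreak

As for large time, the nonlinearity is short range when $\si>1/d$. For $1/d<\si<2/d$, every solution in $\Sigma$ scatters in $L^2$ \cite{TY}, and even in $H^1$ \cite{BGTV}. Scattering in $\Sigma$ holds from the Strauss exponent on \cite{CW,NO}; see \cite{CM} for a recent account. Below this exponent, the pseudo-conformal law is supercritical. The critical quantity is
\begin{equation}\label{eq:crit}
 \big\||x|^{s_*}\e^{-i\frac t2\Delta}u(t)\big\|_{L^2},\qquad s_*=\frac1\si-\frac d2 .
\end{equation}
For short range powers with $0<s_*<1$, scattering in this norm is conjectured in \cite{Ma}, and it follows from the boundedness of \eqref{eq:crit} by \cite{KMMV}. For every $\si>1/d$, Cazenave and Naumkin \cite{CN} exhibited a class of regular, non-vanishing data whose solutions decay at the linear rate $t^{-d/2}$. We know of no earlier example of a regular and localized solution of a short range defocusing equation \eqref{eq:nls} with a slower decay.

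\subsection{New results}

\begin{theorem}[Blow-up]\label{theo:blowup}
Let $\si_1>0$. There exists $d_0$ such that the following holds for all $d\ge d_0$ and all $\si\ge\si_1$. For every integer $m>d/2$, \eqref{eq:nls} with $V=0$ has a radial solution $u\in C([0,1);\Sigma^m)$ such that
\[
 \lim_{t\to1}\,(1-t)^{\frac1{2\si}}\|u(t)\|_{L^\infty}\in(0,\infty).
\]
If $\si$ is an integer, $u_0$ can be taken in the Schwartz class.
\end{theorem}

Since $\Sigma^m\subset L^2\cap L^\infty$, the solution is unique in this class. With $\si_1=1$, we see that beyond some dimension, \emph{no} defocusing equation with an odd power nonlinearity is globally well posed for Schwartz data.

\begin{theorem}[Slow decay]\label{theo:slow}
Let $\kappa_1>0$. There exists $d_0$ such that the following holds for all $d\ge d_0$ and all
\[
 \si=\frac1{d-\kappa}\in\Big(\frac1d,\frac2d\Big),\qquad 0<\kappa\le\kappa_1 .
\]
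For every integer $m>d/2$, \eqref{eq:nls} with $V=0$ has a radial solution $u\in C([0,\infty);\Sigma^m)$ such that
\[
 \lim_{t\to\infty}t^{\frac{d-\kappa}2}\|u(t)\|_{L^\infty}\in(0,\infty).
\]
The limit $u_+$ of $\e^{-i\frac t2\Delta}u(t)$ in $L^2$ satisfies $|\widehat u_+(\xi)|=A|\xi|^{-\kappa}$ near the origin, for some $A>0$. In particular, $|x|^{s_*}u_+\notin L^2$, and \eqref{eq:crit} is unbounded.
\end{theorem}

For these solutions $\|u(t)\|_{L^\infty}^{2\si}$ is of order $1/t$, as in a long range problem, although $\si>1/d$.

The potentials $\frac12\Omega(t)|x|^2$ with $\limsup t^2\Omega(t)<1/4$ are singled out in the last remark of \cite{CDS}. In the model case below, localized linear solutions decay like $t^{-\theta d/2}$, so the nonlinearity is short range when $\theta d\si>1$.

\begin{corollary}\label{cor:pot}
Let $\kappa_1>0$ and $d\ge d_0(\kappa_1)$. Let $0<\si<2/d$ and
\[
 V(t,x)=\frac{\theta(1-\theta)}{2(1+t)^2}|x|^2,\quad\text{with}\quad\theta>\frac12,\quad 0<\kappa:=\frac{\theta d-1/\si}{2\theta-1}\le\kappa_1 .
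\]
For every integer $m>d/2$, \eqref{eq:nls} has a solution $u\in C([0,\infty);\Sigma^m)$ such that $t^{1/(2\si)}\|u(t)\|_{L^\infty}$ has a finite positive limit as $t\to\infty$, while $1/(2\si)<\theta d/2$.
\end{corollary}

Each $\si<2/d$ is covered by an interval of values of $\theta$. All three statements come from solutions of
\begin{equation}\label{eq:v}
 i\d_tv+\frac12\Delta v=t^{\si\kappa-1}|v|^{2\si}v,\qquad t>0,
\end{equation}
which become singular as $t\to0$. For $\omega\in\R$, the function
\begin{equation}\label{eq:vQ}
 v_Q(t,x)=t^{-\frac\kappa2+i\omega}\,Q\Big(\frac x{\sqrt t}\Big)
\end{equation}
solves \eqref{eq:v} if and only if
\begin{equation}\label{eq:Q}
 \frac12\Delta Q-\frac i2\,y\cdot\nabla Q-\Big(\omega+\frac{i\kappa}2\Big)Q=|Q|^{2\si}Q .
\end{equation}

\begin{definition}
A $(\si,\kappa)$-profile is a radial solution $Q\in C^\infty(\R^d)$ of \eqref{eq:Q}, for some $\omega\in\R$, such that
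\begin{equation}\label{eq:symbol}
 |Q(y)|\gtrsim\langle y\rangle^{-\kappa},\qquad |\d^\alpha Q(y)|\le C_\alpha\langle y\rangle^{-\kappa-|\alpha|},\quad\forall\alpha\in\N^d .
\end{equation}
\end{definition}

\begin{theorem}[Existence of profiles]\label{theo:profile}
Let $\si_1,\kappa_1>0$. There exists $d_0$ such that for $d\ge d_0$, a $(\si,\kappa)$-profile exists in each of the following cases:
\begin{itemize}
\item[(a)] $\si\ge\si_1$ and $\kappa=1/\si$;
\item[(b)] $0<\si\le2/d$ and $0<\kappa\le\kappa_1$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not compute $d_0$, and we claim no stability. The powers in Theorem~\ref{theo:slow} satisfy $s_*>1$. The theorem therefore does not contradict the conjecture of \cite{Ma}, but shows that it cannot be extended to the whole short range interval.
\end{remark}

Let us describe the proof of Theorem~\ref{theo:profile}. A decaying radial solution of \eqref{eq:Q} normally has a tail which oscillates like $\e^{i|y|^2/2}$. Condition \eqref{eq:symbol} asks that this tail vanish. This is one complex equation for two real parameters, $|Q(0)|$ and $\omega$. When $d$ is large, the tail is generated near a turning point located at a \emph{complex} value of $|y|^2$. Near that point, the continuation of $\bar Q$ is almost constant, so \eqref{eq:Q} reduces to a holomorphic equation. Its Stokes multiplier is a holomorphic function of an exponent $k$ and of a coupling constant $c$. One zero is explicit, for an unphysical value of $k$, and subharmonicity then yields zeros for the values of $k$ that we need. Finally, the argument of $c$ depends on the physical parameters through a factor $\log d$. It can thus be adjusted at will, and the sign of the nonlinearity plays no role.

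Reading an exponentially small tail from a limiting equation at a complex singularity is the method of Kruskal and Segur \cite{KS}. The subharmonicity argument goes back to Hartogs and Lelong \cite{Le}. To truncate the profiles, we solve the equation starting from the singular time, as in \cite{Me,BW}. We handle non-smooth nonlinearities with non-vanishing solutions, an idea of \cite{CN}.

\subsection{Outline of the paper}

In Section~\ref{sec:complex}, the existence of a profile is reduced to the vanishing of one complex number. Section~\ref{sec:zeros} studies this number as $d\to\infty$ and proves Theorem~\ref{theo:profile}. Theorems~\ref{theo:blowup} and~\ref{theo:slow} and Corollary~\ref{cor:pot} are deduced in Section~\ref{sec:pde}.

\section{The profile equation in the complex domain}\label{sec:complex}

\subsection{A first order system}

Let $\eta=\sqrt{2/(d-2)}$. For $\xi=\xi_1+i\xi_2\in\C$, set
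\[
 z=\e^{\eta\xi},\qquad p=\frac{z-1}\eta,\qquad q=\frac zp=\frac{\eta z}{z-1}.
\]
Primes denote derivatives in $\xi$. Let $\xi_0=i\pi/(2\eta)$. We parametrize $|y|>0$ by the line $\mathcal L=\xi_0+\R$, through $z=i|y|^2/(d-2)$. On radial functions, $y\cdot\nabla=\frac2\eta\d_\xi$ and $\frac12\Delta=\frac iz(\d_\xi^2+\frac1\eta\d_\xi)$. Hence, for $Q(y)=W(\xi)$, \eqref{eq:Q} reads
\begin{equation}\label{eq:W}
 W''-pW'+z\Big(-\frac\kappa2+i\omega+i|W|^{2\si}\Big)W=0\quad\text{on }\mathcal L .
\end{equation}
Complex conjugation on $\mathcal L$ extends holomorphically as
\[
 f^*(\xi)=\overline{f(\bar\xi+i\pi/\eta)} .
\]
Thus $z^*=-z$ and $q^*=\eta z/(z+1)$. Given a normalizing constant $\beta>0$, put
\begin{equation}\label{eq:dict}
 R=\frac{W'}{\beta W},\quad N=\frac{|W|^{2\si}}\beta,\quad k=\frac{-\kappa/2+i\omega}\beta,\quad\gamma=\beta\si,\quad K=k+iN .
\end{equation}
Then \eqref{eq:W} becomes
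\begin{equation}\label{eq:syst}
 R'+\beta R^2-pR+zK=0,\qquad N'=\gamma N(R+R^*).
\end{equation}
Write $R=qK+r$. If $N^*=N$, then $K^*=2\RE k-K$, and \eqref{eq:syst} is equivalent to
\begin{align}
 &N'=\gamma N\big((q-q^*)K+2(\RE k)q^*+g\big),\label{eq:slow}\\
 &r'-pr=-F,\qquad F:=q'K+iqN'+\beta(qK+r)^2,\label{eq:fast}
\end{align}
with $g=r+r^*$.

We also consider \eqref{eq:syst}--\eqref{eq:fast} for $\beta=0$, and for $\eta=0$. In the latter case, by convention, $z=1$, $p=\xi$, $q=1/\xi$, and \emph{all starred functions are zero}. We use three sets of parameters, each with a normalization of $N$.

\begin{itemize}
\item[(A)] $\eta\ge0$ and $\gamma=1$. The numbers $\beta\ge0$ and $c\in\C$ are bounded, and $k$ lies in a compact subset of $\{\RE k<0\}$. With principal branches, let
\[
 N_0=c\,p^k\Big(\frac{z+1}2\Big)^{\bar k}.
\]
We require $N(\xi_0)=N_0(\xi_0)$ if $\eta>0$, and $N=(1+o(1))N_0$ as $\xi_2\to\infty$ if $\eta=0$.
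\item[(B)] $\eta>0$, $\beta=1$ and $0<\gamma\le\eta^2$. The number $\mu\in\C$ is bounded, $\RE\mu\le0$, and $\tau\in[1,4]$. We set
\[
 \lambda=\frac\tau{\log(1/\eta)},\qquad N(\xi_0)=\frac\lambda\gamma,\qquad k=\mu-\frac{i\lambda}\gamma,
\]
so that $K(\xi_0)=\mu$.
\item[(C)] $\eta=0$, $\gamma=1$ and $N=0$. The numbers $\beta\ge0$ and $k\in\C$ are bounded.
\end{itemize}
In all cases $\RE k$ is bounded. Unless otherwise stated, the constants below depend only on the bounded sets just introduced.

Let $\rho\ge4$ and $\eta\rho^2\le1$. We work in the strip (a half-plane if $\eta=0$)
\[
 S=\{\rho\le\xi_2\le\pi/\eta-\rho\},\qquad S^\pm=S\cap\{\pm\xi_1\ge0\},\qquad\Gamma=S^+\cap S^- .
\]
Let $Y=\sin(\eta\xi_2)/\eta$, with $Y=\xi_2$ if $\eta=0$. Then $Y\ge\rho/2$ on $S$, and $Y$ is comparable to $\min(\xi_2,\pi/\eta-\xi_2)$. For $\eta>0$ we have $|z\pm1|\ge\eta Y\max(1,|z|)$ and $q-q^*=\eta/\sinh(\eta\xi)$. Therefore, for all $\eta\ge0$,
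\begin{equation}\label{eq:q}
 |q|,\,|q^*|,\,Y|q'|\le\frac{\min(1,|z|)}Y,\qquad|q-q^*|\le\frac1{Y\cosh(\eta\xi_1)} .
\end{equation}
For $D=S^+$, $S^-$ or $\Gamma$, let $X(D)$ be the Banach space of functions which are continuous on $D$, holomorphic in its interior, and such that
\[
 \|r\|:=\sup_D\,Y^{3/2}\e^{\eta|\xi_1|/2}|r|<\infty .
\]
For $\eta>0$, the map $r\mapsto r^*$ is an isometry of $X(D)$.

\subsection{Two auxiliary problems}

We write $\int^\xi$ for the integral along the following path. If $\eta>0$, it goes horizontally from $\xi_0$ to $\xi_0+\xi_1$, then vertically to $\xi$. If $\eta=0$, it comes vertically from $\xi_1+i\infty$. If $\xi\in D$, the path stays in $D$. Since $Y=1/\eta$ on $\mathcal L$,
\begin{equation}\label{eq:path}
 \int^\xi Y^{-1-\nu}\e^{-\eta|\zeta_1|/2}\,|\dd\zeta|\le C_\nu Y(\xi)^{-\nu},\qquad\nu>0 .
\end{equation}
Set $\ell=1+\eta\max(\xi_1,0)$.

\begin{lemma}\label{lem:slow}
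There exists $M$ such that, for $\rho$ large and $\eta$ small, the following holds. For $g\in X(D)$ with $\|g\|\le4$, the normalized solution $N$ of \eqref{eq:slow} exists on $D$, its values depend holomorphically on $g$, and
\begin{equation}\label{eq:KN}
 |K|\le M\ell,\qquad\gamma|N|\le M .
\end{equation}
In case {\rm(A)}, there is $\nu>0$ such that
\begin{equation}\label{eq:NN0}
 |N-N_0|\le CY^{-\nu}|N_0| .
\end{equation}
In case {\rm(B)}, $K-\mu\e^{-i\tau}\to0$ and $K'\to0$ as $\eta\to0$, uniformly for bounded $\xi\in D$, and uniformly in $g$ and in the parameters.
\end{lemma}

\begin{proof}
There is nothing to prove in case (C). In case (A), $N_0$ solves $N_0'=\gamma(kq+\bar kq^*)N_0$. In case (B), define $N_0$ by this equation and $N_0(\xi_0)=\lambda/\gamma$. Equation \eqref{eq:slow} is of Bernoulli type, and its normalized solution is
\begin{equation}\label{eq:bern}
 N(\xi)=\frac{N_0\,\e^{\gamma G}}{1-i\gamma\int^\xi(q-q^*)N_0\,\e^{\gamma G}},\qquad G(\xi)=\int^\xi g .
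\end{equation}
Existence and holomorphic dependence follow once we know that the denominator does not vanish. By \eqref{eq:path}, $\int^\xi|g|\,|\dd\zeta|\le CY^{-1/2}$.
\smallbreak

\emph{Case} (A). We have $|p|\,|z+1|\ge Y$, because one of the numbers $|z\pm1|$ is at least $1$. Hence $|N_0|\le CY^{\RE k}\le CY^{-\nu}$, for some $\nu\in(0,1/2]$. By \eqref{eq:q} and \eqref{eq:path}, the integral in the denominator is $\O(Y^{-\nu})$. For $\rho$ large, this gives \eqref{eq:NN0} and \eqref{eq:KN}.
\smallbreak

\emph{Case} (B). Let $\kappa=-2\RE\mu\ge0$. From \eqref{eq:q},
\begin{equation}\label{eq:logs}
 \int^\xi\ell\,|q-q^*|\,|\dd\zeta|\le C\log\frac1\eta,\qquad\int^\xi|q^*|\,|\dd\zeta|\le C\log\frac1\eta+\ell(\xi).
\end{equation}
Follow the path from $\xi_0$ as long as $\gamma|N|\le2\lambda$. Since
\begin{equation}\label{eq:Kprime}
 K'=i\gamma N\big((q-q^*)K-\kappa q^*+g\big)
\end{equation}
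and $\lambda\log(1/\eta)\le4$, Gronwall's lemma yields $|K|\le M\ell$. Integrating $N'/N$ and using \eqref{eq:logs} again, we get
\begin{equation}\label{eq:gammaN}
 \gamma N=\lambda\Big(\frac{z+1}{i+1}\Big)^{-\gamma\kappa}\exp\Big(\O\big(\gamma\log\tfrac1\eta\big)\Big).
\end{equation}
As $|z+1|\ge\eta$ and $\gamma\le\eta^2$, this gives $\gamma|N|\le3\lambda/2$ for small $\eta$. By continuity, these bounds hold along the whole path, so the denominator in \eqref{eq:bern} does not vanish.

If $\xi$ is bounded and $\eta\to0$, then $\RE z\ge0$ and $|z|\to1$ on the path. So $\int^\xi|q^*|\,|\dd\zeta|=\O(1)$, and $\gamma N=\lambda(1+o(1))$ by \eqref{eq:gammaN}. In particular $K'(\xi)\to0$. Moreover, \eqref{eq:Kprime} reads $K'=i\lambda(q-q^*)K$, up to a term which tends to zero in $L^1$ of the path. The integrating factor and its inverse are bounded, by \eqref{eq:logs}. Finally,
\[
 \int^\xi(q-q^*)=\log\frac{z-1}{z+1}-\frac{i\pi}2=\log\eta+\O(1).
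\]
Hence $K(\xi)=\mu\e^{i\lambda\log\eta}+o(1)=\mu\e^{-i\tau}+o(1)$.
\end{proof}

\begin{lemma}\label{lem:fast}
Let $F$ be continuous on $D$ and holomorphic in its interior, with $|F|\le Y^{-2}|z|^{1/2}$. If $D=S^\pm$, the equation $r'-pr=-F$ has a unique bounded solution $r=\mathcal TF$. If $D=\Gamma$, let $\mathcal TF$ be the solution which vanishes at $i\rho$. In all cases,
\[
 \|\mathcal TF\|\le C\rho^{-1/2},
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
It suffices to show that $|r|\le CY^{-2}\e^{-\eta|\xi_1|/2}$. Let $P$ be a primitive of $p$.

On $S^-$, we have $\RE p\le-\frac12\min(|\xi_1|,1)$. Set
\[
 r(\xi)=-\int_0^\infty\e^{P(\xi)-P(\xi-s)}F(\xi-s)\,\dd s .
\]
The exponential is $\O(\e^{-s/2})$, so $|r|\le CY^{-2}|z|^{1/2}$, as required.

Now let $\xi$ lie on the lower edge $\xi_2=\rho$ of $S^+$. Since $\eta\rho^2\le1$, we have, for $s\ge0$,
\[
 \RE p(\xi+s)\ge\frac{|z(\xi)|-1}2+\frac s2-1 .
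\]
On this edge, set $r(\xi)=\int_0^\infty\e^{P(\xi)-P(\xi+s)}F(\xi+s)\,\dd s$. Then
\[
 |r|\le Y^{-2}|z|^{1/2}\int_0^\infty\e^{-|z|s/2+2s-s^2/4}\,\dd s\le CY^{-2}|z|^{-1/2}.
\]
Extend $r$ to $S^+$ as a solution of the linear equation. On a vertical line, $|z|\ge1$ is constant and $\RE(ip)=-|z|Y$. As $Y\ge2$ and $|\d_{\xi_2}Y|\le1$, the function $h=Y^2|r|$ satisfies
\[
 \d_{\xi_2}h\le\Big(-|z|Y+\frac2Y\Big)h+|z|^{1/2}\le-|z|h+|z|^{1/2}.
\]
Thus $h\le\max(h_{\mid\xi_2=\rho},|z|^{-1/2})$. This proves the bound on $S^+$, and also on $\Gamma$.

The above bounds on $\RE p$ show that $\e^P$ is unbounded on the lower edge of $S^\pm$, which gives uniqueness.
\end{proof}

\subsection{The splitting function}

\begin{proposition}\label{prop:split}
For $\rho$ large and $\eta$ small, the system \eqref{eq:slow}--\eqref{eq:fast}, with $g=r+r^*$ and $N$ normalized, has a unique solution $(r^\pm,N^\pm)$ on $S^\pm$ such that $\|r^\pm\|\le1$. Set
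\[
 \Theta=r^+(i\rho)-r^-(i\rho).
\]
If $\Theta=0$, the two solutions agree on $\Gamma$, and define a holomorphic solution on $S$. When $\eta=0$, $\Theta$ is holomorphic in $(k,c)$ in case {\rm(A)}, and in $k$ in case {\rm(C)}.
\end{proposition}

\begin{proof}
For independent $r,g\in X(D)$ with $\|r\|\le2$ and $\|g\|\le4$, define $N$ by Lemma~\ref{lem:slow}, and $F=F[r,g]$ by \eqref{eq:fast}. By \eqref{eq:q} and \eqref{eq:KN}, $|N'|\le C\ell/Y$, and
\[
 |F[r,g]|\le C\ell^2\min(1,|z|)\,Y^{-2}\le C_1Y^{-2}|z|^{1/2},
\]
with $C_1$ independent of $\rho$ and $\eta$. At each point, $F[r,g]$ is holomorphic in $(r,g)$. Cauchy's inequality then gives, for $\|r\|,\|\tilde r\|\le1$,
\begin{equation}\label{eq:lip}
 \big|F[r,r+r^*]-F[\tilde r,\tilde r+\tilde r^*]\big|\le C_1\|r-\tilde r\|\,Y^{-2}|z|^{1/2}.
\end{equation}
By Lemma~\ref{lem:fast}, for $\rho$ large, $r\mapsto\mathcal TF[r,r+r^*]$ is a contraction of the closed unit ball of $X(S^\pm)$. This gives existence and uniqueness. When $\eta=0$, no conjugation occurs, so the iterates and their limit are holomorphic in the parameters.

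Suppose that $\Theta=0$. The restriction of $N^\pm$ to $\Gamma$ is given by \eqref{eq:bern} in terms of the restriction of $r^\pm$. So \eqref{eq:lip} applies with $D=\Gamma$. As $r^+-r^-$ vanishes at $i\rho$, Lemma~\ref{lem:fast} yields
\[
 \|r^+-r^-\|_{X(\Gamma)}\le CC_1\rho^{-1/2}\|r^+-r^-\|_{X(\Gamma)}.
\]
Hence $r^+=r^-$ and $N^+=N^-$ on $\Gamma$, and Morera's theorem applies.
\end{proof}

\begin{lemma}\label{lem:profile}
Suppose that $\eta=\sqrt{2/(d-2)}$, $\beta>0$, $\RE k<0$, $N(\xi_0)>0$ and $\Theta=0$. Then there is a $(\si,\kappa)$-profile in dimension $d$, with $\si=\gamma/\beta$ and $\kappa=-2\beta\RE k$.
\end{lemma}

\begin{proof}
In this proof, constants may depend on all the parameters. Since $g^*=g$, $N^*$ solves \eqref{eq:slow} with the same value as $N$ at $\xi_0$. So $N^*=N$. Then $N$ is positive on $\mathcal L$, and $R=qK+r$ solves \eqref{eq:syst}. Define $W$ by $W'=\beta RW$ and $W(\xi_0)=(\beta N(\xi_0))^{1/(2\si)}$. By \eqref{eq:syst}, $|W|^{2\si}=\beta N$ on $\mathcal L$. Hence $Q(y)=W(\xi)$ solves \eqref{eq:Q} for $y\ne0$, with $\omega=\beta\IM k$, and it does not vanish.

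As $\xi_1\to-\infty$, we have $R=\O(|z|^{1/2})=\O(|y|)$. So $Q$ has a nonzero limit at the origin, and $\nabla Q$ is bounded near it. Therefore \eqref{eq:Q} holds in $\mathcal D'(\R^d)$. Since $Q$ does not vanish, it is smooth by elliptic regularity.

In \eqref{eq:slow}, the terms $(q-q^*)K$ and $g$ are integrable on $\mathcal L$, and $2\gamma\RE k=-\si\kappa$. Thus $N$ is comparable to $|z+1|^{-\si\kappa}$ on $\mathcal L$, that is, $|Q|$ is comparable to $\langle y\rangle^{-\kappa}$. Finally, $N$ is bounded on $S$ by \eqref{eq:KN}, hence so is $R$. By Cauchy's inequalities, all the derivatives of $R$ are bounded on $\mathcal L$. This gives $|(y\cdot\nabla)^jQ|\le C_j|Q|$ for all $j$, and \eqref{eq:symbol} follows because $Q$ is radial.
\end{proof}

\section{Zeros of the splitting function: proof of Theorem~\ref{theo:profile}}\label{sec:zeros}

\subsection{The limit of large dimension}

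When $\eta=0$, system \eqref{eq:syst} reads
\begin{equation}\label{eq:inner}
 R'+\beta R^2-\xi R+k+iN=0,\qquad N'=NR,
\end{equation}
with $N\sim c\,\xi^k$ as $\xi_2\to\infty$. We denote the corresponding splitting function by $\Theta_0(\beta,k,c)$. Case (C) is included as $\Theta_0(\beta,k,0)$, with $k\in\C$.

\begin{lemma}\label{lem:limit}
Fix $\rho$ large. For fixed small $\eta>0$, $\Theta$ is continuous with respect to $(k,c)$ in case {\rm(A)}, and to $(\mu,\tau)$ in case {\rm(B)}. Moreover, along any sequence of parameters with $\eta_j\to0$:
\begin{itemize}
\item in case {\rm(A)}, if $(\beta_j,k_j,c_j)\to(\beta,k,c)$ with $c\ne0$, then $\Theta\to\Theta_0(\beta,k,c)$;
\item in case {\rm(B)}, if $\mu_j\e^{-i\tau_j}\to a$, then $\Theta\to\Theta_0(1,a,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Along a sequence of parameters, $r^\pm$, $K^\pm$ and their derivatives are bounded on compact subsets of $S^\pm$, by \eqref{eq:slow}, \eqref{eq:fast} and \eqref{eq:KN}. By Ascoli's theorem, subsequences converge locally uniformly, up to the boundary. Every limit satisfies $\|r\|\le1$. By the uniqueness in Proposition~\ref{prop:split}, it suffices to check that it solves the limiting system, with the right normalization. For fixed $\eta$, this is clear.

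Let $\eta\to0$. Then $p\to\xi$, $q\to1/\xi$ and $q^*\to0$ locally uniformly. In case (B), Lemma~\ref{lem:slow} shows that $K\to a$ and $N'=-iK'\to0$. So the limit of $r$ solves \eqref{eq:fast} in case (C), with $k=a$.

In case (A), we must also treat $r^*$. From \eqref{eq:fast},
\[
 r^*=\frac{(r^*)'+F^*}{p^*},\qquad p^*=-\frac{z+1}\eta .
\]
The functions $r^*$ and $F^*$ are locally bounded. So is $(r^*)'$ in the interior of $S^\pm$, by Cauchy's inequality. Hence $r^*\to0$ in the interior, and the limit solves \eqref{eq:slow}--\eqref{eq:fast} with $\eta=0$ and $g=r$. Its normalization follows from \eqref{eq:NN0}, since $N_0\to c\,\xi^k$.
\end{proof}

\subsection{The limiting equation}

We begin with the linear case. Here $\N$ contains $0$.

\begin{lemma}\label{lem:linear}
If $\Theta_0(\beta,k,0)=0$, then either $\beta>0$ and $\beta k\in\N$, or $\beta=k=0$. Conversely, if $n\in\N$, then $\Theta_0(1,n,0)=0$ for $\rho$ large.
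\end{lemma}

\begin{proof}
If $\Theta_0=0$, then $R$ is a bounded solution of $R'+\beta R^2-\xi R+k=0$ on the line $\R+i\rho$. For $\beta=0$, this reads $(R\,\e^{-\xi^2/2})'=-k\,\e^{-\xi^2/2}$, and integration gives $k=0$.

For $\beta>0$, $W=\exp(\beta\int R)$ solves the Hermite equation $W''-\xi W'+\beta kW=0$, and $W$, $W'$ grow at most exponentially on the line. Let $H_n$ be the Hermite polynomials, $H_n''-\xi H_n'+nH_n=0$. Integration by parts yields
\[
 (\beta k-n)\int_{\R+i\rho}WH_n\,\e^{-\xi^2/2}\,\dd\xi=0 .
\]
If $\beta k\notin\N$, all the moments of $W\e^{-\xi^2/2}$ vanish. The Fourier transform of this function is entire, so $W=0$, which is absurd.

Conversely, $R=H_n'/H_n=n/\xi+\O(|\xi|^{-3})$ solves the equation with $\beta=1$ and $k=n$. For $\rho$ large, $r=R-n/\xi$ lies in the unit ball of both spaces $X(S^\pm)$. By uniqueness, $\Theta_0=0$.
\end{proof}

The following statement is the key point in case (a).

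\begin{proposition}\label{prop:zero}
Let $\beta\ge0$. There exist $k_0$ with $\RE k_0=-1/2$, and $c_0\neq0$, such that for all large $\rho$, $c_0$ is an isolated zero of $\Theta_0(\beta,k_0,\cdot)$.
\end{proposition}

\begin{proof}
For given $(k,c)$, the condition $\Theta_0=0$ does not depend on $\rho$, provided $\rho$ is large. Indeed, if $\rho'>\rho$, the solutions associated with $\rho'$ are restrictions of those associated with $\rho$, by uniqueness. By Proposition~\ref{prop:split}, $\Theta_0=0$ means that $(r^+,N^+)=(r^-,N^-)$ on $\Gamma$. Both pairs solve the same ordinary differential system on $\Gamma$, so they agree for $\xi_2\ge\rho$ as soon as they agree for $\xi_2\ge\rho'$. We may therefore define
\[
 Z=\{(k,c)\ ;\ \RE k<0,\ c\in\C,\ \Theta_0(\beta,k,c)=0\},\qquad Z_k=\{c\ ;\ (k,c)\in Z\}.
\]
On every relatively compact open subset of $\{\RE k<0\}\times\C$, $Z$ is the zero set of a single holomorphic function. In particular, $Z$ is relatively closed. By Lemma~\ref{lem:linear}, $0\notin Z_k$. Hence $Z_k$ is a discrete subset of $\C$, possibly empty. Set
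\[
 U(k)=-\log\operatorname{dist}(0,Z_k)\in[-\infty,\infty).
\]

We claim that $U$ is subharmonic on $\{\RE k<0\}$. It is upper semicontinuous because $Z$ is closed. Suppose that $U(k_1)>-\infty$, and let $c_1\in Z_{k_1}$ have minimal modulus. Take a small disc around $c_1$ which does not contain $0$. By the Weierstrass preparation theorem, for $k$ near $k_1$, $\Theta_0(\beta,k,\cdot)$ has a constant number $l\ge1$ of zeros in this disc, counted with multiplicity. Their product $\Pi(k)$ is holomorphic and does not vanish, and $\Pi(k_1)=c_1^l$. Then
\[
 U(k)\ge-\frac1l\log|\Pi(k)|,
\]
with equality at $k_1$. The right hand side is harmonic, so $U$ has the local sub-mean value property at $k_1$. The claim follows.

Next, \eqref{eq:inner} has the explicit solution
\[
 k=-2,\qquad R=-\frac2\xi,\qquad N=\frac{i(2+4\beta)}{\xi^2}.
\]
Here $r=-iN/\xi$ lies in the unit ball of $X(S^\pm)$ for $\rho$ large. Therefore $(-2,i(2+4\beta))\in Z$, and $U(-2)>-\infty$.

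A subharmonic function on a connected open set, not identically $-\infty$, equals $-\infty$ only on a polar set, and a segment is not polar (see \cite[Chapter~3]{Ra}). So $U(k_0)>-\infty$ for some $k_0$ with $\RE k_0=-1/2$. Any $c_0\in Z_{k_0}$ is suitable.
\end{proof}

\subsection{End of the proof}

We use the following consequence of degree theory. Let $f_j$ be continuous on a closed disc $B$, and converge uniformly to a function $f$, holomorphic near $B$, which vanishes at the center and not on $\d B$. Then $f_j$ has a zero for $j$ large.
\smallbreak

\emph{Case} (a). If the statement fails, there are $d_j\to\infty$ and $\si_j\ge\si_1$ for which no profile exists. We may assume that $\beta_j=1/\si_j$ converges to some $\beta\ge0$. Take $(k_0,c_0)$ from Proposition~\ref{prop:zero}. Let $B$ be a closed disc centered at $c_0$ which contains neither $0$ nor another point of $Z_{k_0}$, and fix a continuous branch of $\arg$ on $B$. We work in case (A), with $\RE k=-1/2$, $|k-k_0|\le1$, $c\in B$, and a fixed large $\rho$.

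At $\xi_0$, we have $p=\sqrt2\,\e^{3i\pi/4}/\eta$ and $(z+1)/2=\e^{i\pi/4}/\sqrt2$. So $N(\xi_0)>0$ if and only if
\begin{equation}\label{eq:real}
 \arg c+(\IM k)\log\frac2\eta\in\frac\pi2+2\pi\Z .
\end{equation}
Let $\vartheta_j\in[0,2\pi)$ be congruent to $\frac\pi2-(\IM k_0)\log(2/\eta_j)$ modulo $2\pi$, and set
\[
 k_j(c)=k_0+i\,\frac{\vartheta_j-\arg c}{\log(2/\eta_j)},\qquad c\in B .
\]
Then \eqref{eq:real} holds, and $k_j\to k_0$ uniformly on $B$. Let $f_j(c)$ be the value of $\Theta$ for the parameters $(\eta_j,\beta_j,k_j(c),c)$. By Lemma~\ref{lem:limit}, $f_j$ is continuous and converges uniformly on $B$ to $\Theta_0(\beta,k_0,\cdot)$. So $f_j$ has a zero for $j$ large. Lemma~\ref{lem:profile} then provides a $(\si_j,1/\si_j)$-profile in dimension $d_j$, a contradiction.
\smallbreak

\emph{Case} (b). Suppose again that no profile exists along a sequence $d_j\to\infty$, $0<\si_j\le2/d_j$, $0<\kappa_j\le\kappa_1$. Fix an integer $n\ge1+\kappa_1/2$, and let $B=\{|a-n|\le1/2\}$. For $a\in B$, set
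\[
 \mu_j(a)=-\frac{\kappa_j}2+i\sqrt{|a|^2-\frac{\kappa_j^2}4},\qquad\tau_j(a)=\arg\mu_j(a)-\arg a .
\]
As $\arg\mu_j\in(\pi/2,\pi)$ and $|\arg a|\le\pi/6$, we have $\tau_j\in[1,4]$. Moreover, $\mu_j\e^{-i\tau_j}=a$. Let $f_j(a)$ be the value of $\Theta$ in case (B) for these parameters, with $\gamma=\si_j\le\eta_j^2$ and a fixed large $\rho$. By Lemma~\ref{lem:limit}, $f_j$ is continuous and converges uniformly to $\Theta_0(1,\cdot,0)$. By Lemma~\ref{lem:linear}, the only zero of this function in $B$ is $n$. So $f_j$ has a zero for $j$ large. Since $N(\xi_0)=\lambda/\gamma>0$, Lemma~\ref{lem:profile} provides a $(\si_j,\kappa_j)$-profile. This contradiction completes the proof of Theorem~\ref{theo:profile}.

\begin{remark}
In case (a), the sign of the nonlinearity is used only in \eqref{eq:real}. Replacing $\pi/2$ with $-\pi/2$ there gives profiles for the focusing equation. Also, for fixed $\si$, the bound $|N|\le CY^{-1/2}$ shows that $\|Q\|_{L^\infty}^{2\si}=\O(d^{-1/4})$. In contrast with \cite{MRRS}, the nonlinearity is thus weak in physical space. It acts at leading order only near the complex turning points $z=\pm1$.
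\end{remark}

\section{Localized solutions: proof of Theorems~\ref{theo:blowup} and~\ref{theo:slow}}\label{sec:pde}

\subsection{Truncation of a profile}

For $\kappa<d/2$, the solution \eqref{eq:vQ} has infinite mass. The bounds \eqref{eq:symbol} allow us to modify it away from the origin.

\begin{proposition}\label{prop:trunc}
Let $Q$ be a $(\si,\kappa)$-profile with $0<\kappa<d/2$. Let $m>d/2$ be an integer, and $T>0$. Then \eqref{eq:v} has a radial solution $v\in C((0,T];\Sigma^m)$ such that:
\begin{itemize}
\item $v-v_Q$ is bounded on $(0,T]\times\R^d$;
\item $v(t)\to v_0$ in $L^2$ as $t\to0$, where $|v_0(x)|=A|x|^{-\kappa}$ near the origin, with $A>0$.
\end{itemize}
If $\si$ is an integer, $v$ can be chosen with values in the Schwartz class.
\end{proposition}

\begin{proof}
The scaling $v\mapsto a^{\kappa-2i\omega}v(a^2t,ax)$ preserves \eqref{eq:v} and $v_Q$, so it suffices to treat one small $T\le1$. Let $f(v)=|v|^{2\si}v$. As a map on $\R^2\setminus\{0\}$, it is smooth, with $|f^{(l)}(v)|\le C_l|v|^{2\si+1-l}$. Set
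\[
 n=m+d,\qquad J=2(n+d),\qquad\delta=\min(1,\si,\si\kappa).
\]

\emph{Step 1: an approximate solution.} By \eqref{eq:symbol}, $|v_Q|$ is comparable to $(\sqrt t+|x|)^{-\kappa}$, and $|\d^\alpha v_Q|\lesssim(\sqrt t+|x|)^{-\kappa-|\alpha|}$. Since $t^{\si\kappa-1}$ is integrable at $0$, \eqref{eq:v} shows that $v_Q(t)$ converges in $C^\infty(\R^d\setminus\{0\})$ as $t\to0$. By scaling, the limit is $A_0|x|^{-\kappa+2i\omega}$, with $A_0\ne0$. Let $\phi$ be smooth, radial and positive, equal to $1$ for $|x|\le2$ and to $|x|^{\kappa-n}$ for $|x|\ge3$. Define $v_0=A_0|x|^{-\kappa+2i\omega}\phi$ and, for $|x|\ge1$,
\[
 v_{j+1}(t)=v_0+i\int_0^t\Big(\frac12\Delta v_j(s)-s^{\si\kappa-1}f(v_j(s))\Big)\dd s .
\]
We claim that for $j\ge1$, $|x|\ge1$, and $t$ small depending on $j$,
\begin{equation}\label{eq:picard}
 |\d^\alpha(v_j-v_{j-1})|\le C_{j,\alpha}\,t^{j\delta}|x|^{-n-j\delta-|\alpha|}.
\end{equation}
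This is clear for $j=1$. If it holds up to $j$, then for small $t$, any convex combination $w$ of $v_j$ and $v_{j-1}$ satisfies $|w|\gtrsim|x|^{-n}$ and $|\d^\alpha w|\lesssim|x|^{-n-|\alpha|}$. Hence $|\d^\alpha(f'(w))|\lesssim|x|^{-2\si n-|\alpha|}$, and \eqref{eq:picard} follows for $j+1$. On the annulus $1\le|x|\le2$, $v_Q$ is a fixed point of the iteration. The same induction gives $v_Q-v_j=\O(t^{(j+1)\delta})$ there, with all space derivatives.

Let $\chi$ be a radial cut-off, equal to $1$ for $|x|\le1$ and supported in $|x|\le2$. Set
\[
 v_{\rm a}=\chi v_Q+(1-\chi)v_j,\qquad\mathcal E=i\d_tv_{\rm a}+\frac12\Delta v_{\rm a}-t^{\si\kappa-1}f(v_{\rm a}).
\]
The error $\mathcal E$ vanishes for $|x|\le1$. For $|x|\ge2$, it equals
\[
 \frac12\Delta(v_j-v_{j-1})-t^{\si\kappa-1}\big(f(v_j)-f(v_{j-1})\big).
\]
On the annulus, it is $\O(t^{j\delta-1})$ with all space derivatives. Given $L>J$, we choose $j$ with $j\delta\ge L+1$. Then
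\begin{equation}\label{eq:error}
 \|\mathcal E(t)\|_{\Sigma^J}\le C_Lt^L .
\end{equation}
Moreover, for $|\alpha|\le J$ and $t\le T(L)$,
\begin{equation}\label{eq:va}
 C^{-1}\langle x\rangle^{-n}\le|v_{\rm a}|\le Ct^{-\kappa/2},\qquad|\d^\alpha v_{\rm a}|\le Ct^{-|\alpha|/2}|v_{\rm a}| .
\end{equation}
Here $C$ does not depend on $L$, because \eqref{eq:picard} makes $v_j-v_0$ negligible compared to $v_0$ when $T(L)$ is small.
\smallbreak

\emph{Step 2: the correction.} We seek $v=v_{\rm a}+h$, where $h$ is a fixed point of
\[
 \Phi h(t)=-i\int_0^t\e^{i\frac{t-s}2\Delta}\Big(s^{\si\kappa-1}\big(f(v_{\rm a}+h)-f(v_{\rm a})\big)-\mathcal E\Big)(s)\,\dd s .
\]
Let $\|h\|_t=\sum_{|\alpha|+|\alpha'|\le J}t^{|\alpha|/2}\|x^{\alpha'}\d^\alpha h\|_{L^2}$. Let $\mathcal B$ be the set of radial $h\in C((0,T];L^2)$ such that $\|h(t)\|_t\le t^L$ on $(0,T]$. It is complete for the distance $\sup_tt^{-L}\|h(t)-\tilde h(t)\|_{L^2}$. The identity $x\,\e^{i\frac t2\Delta}=\e^{i\frac t2\Delta}(x-it\nabla)$ implies, for $0<s\le t\le1$,
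\[
 \|\e^{i\frac{t-s}2\Delta}h\|_t\le C\|h\|_t\le C(t/s)^{J/2}\|h\|_s .
\]

For $h\in\mathcal B$ and $|\alpha|\le J/2$, Sobolev embedding gives $\langle x\rangle^n|\d^\alpha h|\le Ct^{L-J/2}$. Hence $|\d^\alpha h|\le|v_{\rm a}|/2$ if $T$ is small. Write $f(v_{\rm a}+h)-f(v_{\rm a})=\int_0^1f'(v_{\rm a}+\vartheta h)h\,\dd\vartheta$, and differentiate at most $J$ times. Each resulting term is bounded by $C|v_{\rm a}|^{2\si-l}$ times a product of $l+1$ derivatives of $v_{\rm a}$ or $h$, at least one factor coming from $h$. We keep in $L^2$, together with the weight, a derivative of $h$ of highest order. The other derivatives of $h$ have order at most $J/2$, so they are bounded by $|v_{\rm a}|$. The derivatives of $v_{\rm a}$ are bounded by \eqref{eq:va}. We obtain
\[
 t^{\si\kappa-1}\|f(v_{\rm a}+h)-f(v_{\rm a})\|_t\le\frac Ct\|h\|_t .
\]
Similarly, $t^{\si\kappa-1}|f(v_{\rm a}+h)-f(v_{\rm a}+\tilde h)|\le Ct^{-1}|h-\tilde h|$ for $h,\tilde h\in\mathcal B$. With \eqref{eq:error}, we infer
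\[
 \|\Phi h(t)\|_t\le\Big(\frac{C_0}{L-J/2}+C_L'\,t\Big)t^L,
\]
and $\Phi$ has Lipschitz constant at most $C_0/L$, where $C_0$ does not depend on $L$. Choose $L$ large, then $T$ small. Then $\Phi$ is a contraction of $\mathcal B$. The integrand in $\Phi h$ belongs to $L^1((0,T);\Sigma^J)$, so the fixed point lies in $C([0,T];\Sigma^J)$ and vanishes at $t=0$. Since $n>m+d/2$, we have $v\in C((0,T];\Sigma^m)$. The boundedness of $v-v_Q$ is clear. The convergence $v(t)\to v_0$ in $L^2$ follows by dominated convergence, as $\kappa<d/2$.
\smallbreak

\emph{Step 3: integer $\si$.} Now $f$ is a polynomial, so no lower bound on $v_{\rm a}$ is needed. We take $\phi=\chi(\cdot/2)$, and replace \eqref{eq:va} with $|\d^\alpha v_{\rm a}|\le Ct^{-(\kappa+|\alpha|)/2}$. Then $v_{\rm a}$ is compactly supported. For each large $J$, the previous steps give a solution $v^J\in C((0,T_J];\Sigma^J)$, and we may require $L\ge J$.

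For small $t$, $|v^J|\le2\|Q\|_{L^\infty}t^{-\kappa/2}$. So for $J'\ge J$, the quantity $y(t)=\|v^J(t)-v^{J'}(t)\|_{L^2}$ satisfies $y(t)\le(t/s)^{C}y(s)$ for small $s\le t$, with $C$ depending only on $Q$ and $\si$. On the other hand, $y(s)=\O(s^J)$. If $J>C$, then $v^J=v^{J'}$ for small $t$. Bounded solutions of an equation with polynomial nonlinearity propagate the $\Sigma^{J'}$ regularity. Hence $v^J(t)\in\Sigma^{J'}$ for all $J'$ and all $t\in(0,T_J]$.
\end{proof}

\subsection{Finite time blow-up}

Let $\si\ge\si_1$ and $\kappa=1/\si$. Take $d$ so large that Theorem~\ref{theo:profile}(a) applies and $d>2/\si_1$. Then \eqref{eq:v} is \eqref{eq:nls} with $V=0$. Let $v$ be given by Proposition~\ref{prop:trunc} with $T=1$. The function $u(t,x)=\bar v(1-t,x)$ solves \eqref{eq:nls}, and
\[
 u(t,x)=(1-t)^{-\frac1{2\si}-i\omega}\,\bar Q\Big(\frac x{\sqrt{1-t}}\Big)+\O(1)
\]
uniformly on $[0,1)\times\R^d$. This proves Theorem~\ref{theo:blowup}.

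\subsection{Lens transform and slow decay}

Let $\si$, $\theta$ and $\kappa$ be as in Corollary~\ref{cor:pot}. Take $d$ so large that Theorem~\ref{theo:profile}(b) applies and $d>2\kappa_1$. Theorem~\ref{theo:slow} corresponds to $\theta=1$. Set
\[
 b(t)=(1+t)^\theta,\qquad s(t)=\int_t^\infty\frac{\dd t'}{b(t')^2}=\frac{(1+t)^{1-2\theta}}{2\theta-1}.
\]
Then $\ddot b+\theta(1-\theta)(1+t)^{-2}b=0$. Let $v$ be given by Proposition~\ref{prop:trunc} with $T=s(0)$. As in \cite[Section~4]{CDS}, up to a time reversal, define
\[
 u(t,x)=\frac a{b(t)^{d/2}}\;\bar v\Big(s(t),\frac x{b(t)}\Big)\exp\Big(\frac{i\dot b(t)}{2b(t)}|x|^2\Big),\qquad a^{2\si}=(2\theta-1)^{1-\si\kappa}.
\]
A direct computation shows that $u$ solves \eqref{eq:nls}, provided that $s^{\si\kappa-1}=a^{2\si}b^{2-d\si}$. This identity amounts to $(2\theta-1)(1-\si\kappa)=\theta(2-d\si)$, which is the definition of $\kappa$. We have $u\in C([0,\infty);\Sigma^m)$, and as $t\to\infty$,
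\[
 \|u(t)\|_{L^\infty}\sim a\|Q\|_{L^\infty}\,b(t)^{-d/2}s(t)^{-\kappa/2}\sim C\,t^{-\frac{\theta d}2+\frac{(2\theta-1)\kappa}2}=C\,t^{-\frac1{2\si}},
\]
with $C>0$. This proves Corollary~\ref{cor:pot}, and the decay rate in Theorem~\ref{theo:slow}.

Finally, let $\theta=1$. Since $v(s)\to v_0$ in $L^2$,
\[
 u(t,x)=\frac1{(1+t)^{d/2}}\,\bar v_0\Big(\frac x{1+t}\Big)\e^{i\frac{|x|^2}{2(1+t)}}+o(1)\quad\text{in }L^2 .
\]
By the usual large time asymptotics of the free group, $\e^{-i\frac t2\Delta}u(t)$ converges in $L^2$ to some $u_+$ with $|\widehat u_+|=|v_0|$, for the unitary Fourier transform. Now $s_*=d/2-\kappa$, so $\dot H^{s_*}\subset L^{d/\kappa}$, whereas $v_0\notin L^{d/\kappa}$. Hence $|x|^{s_*}u_+\notin L^2$, and \eqref{eq:crit} is unbounded by Fatou's lemma. The proof of Theorem~\ref{theo:slow} is complete.

\end{document}
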